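\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On conical Fourier multipliers and Radon transforms at $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B15, 42B20, 42B25}

\begin{abstract}
We show that the Bochner--Riesz multiplier for the light cone in $\R^{d+1}$, at the critical index $(d-1)/2$, is not of weak type $(1,1)$ for any $d\ge2$. For even $d$ the operator is a singular Radon transform. The result comes from a general construction, which shows that a homogeneous singular integral or maximal function carried by a smooth cone can be of weak type $(1,1)$ only if the cone is flat.
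\end{abstract}
\maketitle

\section*{Introduction}

This paper settles the case $p=1$ of the endpoint problem for the cone multiplier studied by Heo, Nazarov and Seeger in \cite{hns2}. Their weak type bounds for $p>1$ were deduced from a single upper bound for superpositions of spherical measures \cite{hns1}. From a single lower bound for dilates of surface measure we shall deduce that the weak type inequality is false at $p=1$.

Let $\Sigma$ be a bounded $C^\infty$ submanifold of $\R^n$ with $1\le\dim\Sigma\le n-1$ and with finite surface measure $\sigma$. For $r>0$ define $\sigma_r$ by
\[
\langle\sigma_r,F\rangle=\int_\Sigma F(ry)\,d\sigma(y),
\]
so that the total mass does not depend on $r$. We call $\Sigma$ \emph{curved} if its second fundamental form does not vanish identically. A piece of the light cone is curved in this sense. Lebesgue measure is denoted by $|\cdot|$.

\begin{theorem}\label{lower}
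Suppose that $\Sigma$ is curved. Then there is a constant $C_\Sigma$ with the following property. For every $A>0$ there is a nonnegative $F\in C_c^\infty(\R^n)$, supported in $\{|x|\le C_\Sigma\}$, such that $\|F\|_1\le C_\Sigma$ and
\[
\Big|\Big\{x:\ |x|\ge A,\ \sup_{j\ge0}\,\sigma_{2^j}*F(x)>1\Big\}\Big|\ge A .
\]
\end{theorem}

\section{Statement of results}

An operator $T$ is of weak type $(1,1)$ if $|\{|TF|>\alpha\}|\le C\alpha^{-1}\|F\|_1$ for all $F\in C_c^\infty$ and all $\alpha>0$. For $(\xi,\tau)\in\R^d\times\R$ let
\[
\rho_\lambda(\xi,\tau)=\Big(1-\frac{|\xi|^2}{\tau^2}\Big)_+^\lambda,\qquad
T_\lambda F=\cF^{-1}[\rho_\lambda\widehat F].
\]
For $p<\frac{2d}{d+1}$ the critical index is $\lambda(p)=d(\frac1p-\frac12)-\frac12$. Boundedness on $L^p$ for $p>1$ and $\lambda>\lambda(p)$ follows from local smoothing for the wave equation. We refer to Wolff \cite{wolff} for the first sharp results, to Guth, Wang and Zhang \cite{gwz} for $d=2$, and to the exposition \cite{wang} of the proof recently announced by OpenAI in all dimensions.

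At $\lambda=\lambda(p)$ a weak type $(p,p)$ inequality is conjectured, and it is proved in \cite{hns2} for $d\ge4$ and $1<p<\frac{2(d-1)}{d+1}$. Three results support it for $p=1$, where the index is $\frac{d-1}2$. The Bochner--Riesz means of this order in $\R^d$ are of weak type $(1,1)$, by Christ \cite{christ}. So is the cone multiplier, for $d\ge4$, once it is localized to $|\tau|\approx1$, by Heo, Hong and Yang \cite{hhy}. Finally, it is remarked in \cite{hns2}, on the basis of Hong's estimates \cite{hong}, that $T_{(d-1)/2}$ maps $H^1$ to $L^{1,\infty}$ when $d\ge4$. Nevertheless we have

\begin{theorem}\label{cone}
Let $d\ge2$. Then $T_{(d-1)/2}$ is not of weak type $(1,1)$ on $\R^{d+1}$.
\end{theorem}

For odd $d$ the reason is elementary, since the kernel does not belong to $L^{1,\infty}$. The substance of the theorem is the case of even $d$, which includes the classical cone multiplier in $\R^3$. Away from the origin the kernel is then a constant multiple of
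\[
|x|^{-d}\big[\delta(t-|x|)+\delta(t+|x|)\big]+O\big(|(x,t)|^{-d-1}\big),
\]
and its dyadic pieces are uniformly bounded on $L^1$. This case is contained in the following result on homogeneous singular integrals.

\begin{theorem}\label{singular}
Let $V$ be a compact $C^\infty$ submanifold of $S^{n-1}$, $1\le\dim V\le n-2$, with surface measure $\varsigma$, and let $\Omega\in C(V)$. Let $\cK_0$ be locally integrable on $\R^n\setminus\{0\}$ and belong to $L^q(\{|x|\ge1\})$ for some $q\in[1,\infty)$. Let $T$ be an operator such that, for $F\in C_c^\infty$ and $x\notin\supp F$,
\begin{equation}\label{Tdef}
TF(x)=\int_0^\infty\!\!\int_V\Omega(y)F(x-ry)\,d\varsigma(y)\frac{dr}r+\cK_0*F(x).
\end{equation}
If $T$ is of weak type $(1,1)$, then the second fundamental form of $V$ in $S^{n-1}$ vanishes at every point where $\Omega\ne0$.
\end{theorem}

Suppose for example that $V$ is connected and real analytic, that $\Omega$ is smooth, has mean zero and is not identically zero, and that $\cK_0=0$. Then the principal value operator \eqref{Tdef} is of weak type $(1,1)$ \emph{if and only if} $V$ is a great subsphere. The sufficiency is the Calder\'on--Zygmund theorem in the span of $V$. Thus smoothness of the cone and of the density does not compensate for the singularity of the measure $\Omega\,d\varsigma$. By contrast, for densities in $L\log L(S^{n-1})$ the weak type inequality holds, by Christ and Rubio de Francia \cite{crdf} and Seeger \cite{seeger}.

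For maximal functions we obtain a characterization in every codimension, and $\Sigma$ need not be a cone.

\begin{theorem}\label{maximal}
Let $\Sigma$ be connected. The operator $F\mapsto\sup_{j\in\Z}|\sigma_{2^j}*F|$ is of weak type $(1,1)$ if and only if $\Sigma$ is an open subset of a linear subspace of $\R^n$.
\end{theorem}

\begin{corollary}\label{diverge}
If $\Sigma$ is curved, there is a nonnegative $f\in L^1(\R^n)$ such that $\limsup_{j\to\infty}\sigma_{2^{-j}}*f=\infty$ almost everywhere. In particular, for $d\ge2$ there is a nonnegative $f\in L^1(\R^{d+1})$ with
\[
\limsup_{r\to0}\ r^{-d}\int_{|y|<r}f(x-y,t-|y|)\,dy=\infty\quad\text{for almost every }(x,t).
\]
\end{corollary}

For the $L^p$ theory of such operators see Stein and Wainger \cite{swa}. Near $L^1$, under various curvature assumptions, there are $L\log L$ bounds by Christ and Stein \cite{cs}, Hardy space bounds by Christ \cite{christ}, and $L\log\log L$ bounds by Seeger, Tao and Wright \cite{stw}. These papers leave the weak type $(1,1)$ question open. Our construction gives no useful rate of growth, and we do not determine the optimal Orlicz class.

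\medskip

{\it Remark.} Far from the support of $F$ the function $\sigma_r*F$ is essentially a projection of $F$ along a tangent plane of $\Sigma$. All dilates have the same tangent planes, so all scales see the same projections, and it is not enough to prescribe these. We distinguish the scales by their curvature instead. This is done with a set of pairs (point, tangent direction) whose mass $\eta$ is very small, but which produces level sets of total measure $N\eta$, with $N$ large (\S\ref{proj}). We then show that this set can be held in reserve while the remaining pairs are used again at much larger scales (\S\ref{main}). About $1/\eta$ repetitions give Theorem \ref{lower} (\S\ref{proofs}). The cone multiplier is treated in \S\ref{conesec}.

The building block is the classical compression of Besicovitch sets, brought into multiplier theory by Fefferman \cite{feff}. We use it in the digit form found in Sawyer \cite{sawyer} and Keich \cite{keich}, together with C\'ordoba's counting of crossings \cite{cordoba}. The idea of concentrating some projections while sparing the others comes from the venetian blinds of Davies \cite{davies} and Falconer \cite{falconer}.

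\section{Preliminaries}

We shall use the Paley--Zygmund inequality in the following form.

\begin{lemma}\label{pz}
Let $V\ge0$ vanish outside a set of measure at most $S$. Suppose that $\int V=P>0$ and $\int V^2\le BP^2/S$. Then $|\{V>P/(2S)\}|\ge S/(4B)$.
\end{lemma}

\begin{proof}
The integral of $V$ over this set is at least $P/2$. Apply the Cauchy--Schwarz inequality.
\end{proof}

Points of the plane are written $z=(u,b)$. For $a\in\R$ the projection
\[
\pi_ag(\beta)=\int g(u,\beta+au)\,du
\]
is the density of the image of $g\,dz$ under $(u,b)\mapsto b-au$. For $g,g'\ge0$ and a Borel set $J$, the substitution $(b,b')=(\beta+au,\beta+au')$ gives
\begin{equation}\label{crossing}
\int_J\langle\pi_ag,\pi_ag'\rangle\,da=\iint\one_J\Big(\frac{b-b'}{u-u'}\Big)\frac{g(z)g'(z')}{|u-u'|}\,dz\,dz' .
\end{equation}

\medskip
\noindent{\bf Venetian blinds.}
Let $K\ge2$ be an integer and let $a_1,\dots,a_L$ be a monotone sequence in $[0,1]$. Put $\psi(b)=(2-|4b-2|)_+$ and $g_L(u,b)=\one_{[0,1)}(u)\psi(b)$. For $k=L,\dots,1$ define
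\begin{equation}\label{blind}
g_{k-1}=\sum_{e=0}^{K-1}g_{k,e},\qquad g_{k,e}(z)=K\,g_k\big(Kz-e(1,a_k)\big).
\end{equation}
Each $g_k$ is a probability density supported in $[0,1]^2$. It depends only on $a_{k+1},\dots,a_L$, it is Lipschitz in $b$, and $\int g_k(u,b)\,db=1$ for $0\le u<1$. By iteration,
\begin{equation}\label{nodes}
g_0(z)=K^k\sum_{\be}g_k\big(K^k(z-z_\be)\big),\qquad z_\be=(u_\be,b_\be)=\sum_{i=1}^ke_iK^{-i}(1,a_i),
\end{equation}
where $\be$ runs over $\{0,\dots,K-1\}^k$. We set
\[
E_k(a)=\|\pi_ag_k\|_2^2,\qquad D_k=\sup\{|b-a_ku|:(u,b)\in\supp g_k\}.
\]

\begin{lemma}\label{blindlemma}
For $1\le k\le L$ the following statements hold.

(i) $D_k\le2\max_{k\le i<L}|a_{i+1}-a_i|+K^{k-L}$, and $\sum_kD_k\le4$.

(ii) $\pi_ag_{k-1}$ is supported in $\{|\beta|\le|a-a_k|+D_k/K\}$, and
\[
|\supp\pi_ag_0|\le2|a-a_k|+2D_k/K.
\]

(iii) $E_L\le2$, $\|\pi_ag_{k,e}\|_2^2=E_k(a)/K$, and $E_{k-1}=E_k+X_k$, where $X_k\ge0$ and
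\[
\int_\R X_k\,da\le2+2\log K,\qquad\int_{|a-a_k|\ge\delta}X_k\,da\le\frac{4D_k}\delta\quad(\delta>0).
\]
\end{lemma}

\begin{proof}
By \eqref{blind},
\begin{equation}\label{thin}
|b-a_ku|\le D_k/K\quad\text{on }\supp g_{k-1}.
\end{equation}
As $0\le u\le1$, this gives the first part of (ii). The second part follows from \eqref{nodes}, with $k-1$ in place of $k$. It also gives $D_{k-1}\le|a_k-a_{k-1}|+D_k/K$. Since $D_L\le1$ we obtain
$D_k\le\sum_{i=k}^{L-1}K^{k-i}|a_{i+1}-a_i|+K^{k-L}$, and (i) follows.

For (iii) note that $\pi_ag_L\le2$ and that $\pi_ag_{k,e}(\beta)=\pi_ag_k(K\beta+e(a-a_k))$. Hence the diagonal terms in $\|\sum_e\pi_ag_{k,e}\|_2^2$ add up to $E_k(a)$, and $X_k$ is the sum of the other terms. By \eqref{crossing}, $\int_JX_k$ is the integral of $|u-u'|^{-1}$ against $g_{k-1}\otimes g_{k-1}$ over the pairs which satisfy $\lfloor Ku\rfloor\ne\lfloor Ku'\rfloor$ and span a line with slope in $J$. On the pairs with $\lfloor Ku\rfloor\ne\lfloor Ku'\rfloor$ the variable $t=|u-u'|\in[0,1]$ has density at most $2\min(1,Kt)$. This gives the first bound. If the slope differs from $a_k$ by at least $\delta$, then $t\le2D_k/(K\delta)$ by \eqref{thin}, which gives the second.
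\end{proof}

\section{Inequalities for projections}\label{proj}

We fix positive integers $\gamma$ and $N$. In this section $c$ and $C$ are positive constants depending only on $\gamma$. The first lemma provides a weight whose projection with slope $s$ has height proportional to $s^{-\gamma}$, on $N$ dyadic intervals of slopes.

\begin{lemma}\label{selector}
There are $\alpha>0$, $\nu\in2^{-\mathbb N}$ and a function $\chi:\R^2\to[0,1]$, with period $1$ in the first variable and period $2$ in the second, such that the following holds.

(i) On each strip $j\nu\le u<(j+1)\nu$, $\chi(u,\vp)$ is a Lipschitz function of $\vp$ alone. It is nonzero precisely on one open interval of length $\nu$ in each period.

(ii) If $P_s(\vp)=\int_0^1\chi(u,\vp+su)\,du$ and $G_s=\{\vp\in[-1,1]:P_s(\vp)>\alpha s^{-\gamma}\}$, then
\[
\int_{2^{-N}}^1\alpha s^{-\gamma}|G_s|\,\frac{ds}s\ge cN\nu .
\]
\end{lemma}

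\begin{proof}
Let $m$ be a large integer, depending on $N$ and $\gamma$. For $1\le i\le N+1$ put $J_i=[2^{-i},2^{1-i}]$ and $\Delta_i=2^{-m-\gamma i}$. Divide each $J_i$ into intervals of length $\Delta_i$; there are at least $2^m$ of them. Let $a_1>\dots>a_L$ be all the division points, and form $g_0$ with $K=2$.

Let $i\le N$ and $s\in J_i$. Choose $a_k\in J_i$ with $|s-a_k|\le\Delta_i$. All later gaps are at most $\Delta_i$, and $L-k\ge2^m$. Hence $D_k\le3\Delta_i$ for large $m$, and Lemma \ref{blindlemma}(ii) gives
\[
|\supp\pi_sg_0|\le5\Delta_i .
\]
Next we use $E_0\le2+\sum_kX_k$. At most $C|J_i|/\Delta_i$ of the $a_k$ are within distance $2^{-i-1}$ of $J_i$, and for these $\int X_k\le4$. By Lemma \ref{blindlemma} the remaining terms contribute at most $2^{i+3}\sum_kD_k\le2^{i+5}$ to the integral over $J_i$. Thus, for large $m$,
\[
\int_{J_i}\|\pi_sg_0\|_2^2\,ds\le C|J_i|/\Delta_i .
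\]
Lemma \ref{pz}, applied on $J_i\times\R$, now yields
\begin{equation}\label{Ji}
\big|\{(s,\vp)\in J_i\times\R:\ \pi_sg_0(\vp)>(10\Delta_i)^{-1}\}\big|\ge c|J_i|\Delta_i .
\end{equation}

Put $\nu=2^{-L}$ and $\alpha=2^m\nu/20$. Let $\chi=\nu g_0/2$ on $[0,1)\times[0,2)$, and extend it periodically. Then $0\le\chi\le1$ and (i) holds, by \eqref{nodes} with $k=L$. Moreover $P_s\ge\frac\nu2\pi_sg_0$, and $\pi_sg_0$ is supported in $[-1,1]$. Therefore every $(s,\vp)$ in the set \eqref{Ji} has $\vp\in G_s$. On $J_i$ we have $\alpha s^{-\gamma-1}\ge c\nu/(|J_i|\Delta_i)$, so each of the $N$ intervals contributes at least $c\nu$ to the integral in (ii).
\end{proof}

We now combine this weight with a second blind. The resulting density has very high projections for slopes in $[0,1]$, but is under control for slopes outside $[-1,2]$. It is essential that $\eta$ below does not depend on $H$.

\begin{proposition}\label{model}
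There is $\eta=\eta(N,\gamma)>0$ with the following property. For arbitrarily large $H$ one can find a bounded probability density $g$ supported in $[0,1]^2$ and a function $\omega:\R^3\to[0,1]$ which satisfy (i)--(iv).

(i) Uniformly in $u$, $g(u,b)$ is Lipschitz in $b$ and $\omega(u,a,\vp)$ is Lipschitz in $(a,\vp)$. The function $\omega$ has period $2$ in $\vp$ and vanishes for $a\notin[0,1]$.

(ii) For $T>0$,
\[
\int_{[-T,T]\setminus[-1,2]}\|\pi_ag\|_2^2\,da\le4T+16 .
\]

(iii) For all sufficiently large $\lambda$ and all $\vp_0\in\R$, the set
\[
\{(u,a)\in[0,1)\times\R:\ \omega(u,a,\vp_0-\lambda a)\ne0\}
\]
is a finite union of rectangles, and its section over each $u$ has measure at most $\eta$.

(iv) Let
\[
W_s(a,\beta,\vp)=\int g(u,\beta+au)\,\omega(u,a,\vp+su)\,du .
\]
For $(a,s)\in[0,1]\times[2^{-N},1]$ put
\[
m(a,s)=Hs^{-\gamma}\,\big|\{(\beta,\vp)\in\R\times[-1,1]:\ W_s(a,\beta,\vp)>Hs^{-\gamma}\}\big|,
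\]
and put $m(a,s)=0$ otherwise. Then
\[
\iint m(a,s)\,\frac{ds}s\,da\ge cN\eta .
\]
\end{proposition}

\begin{proof}
Let $\chi,\alpha,\nu$ be as in Lemma \ref{selector}. The total variation of $u\mapsto\chi(u,\vp+su)$ on $[0,1)$ is bounded, uniformly for $\vp\in\R$ and $0\le s\le1$. Choose an integer $K>16$ such that $K\alpha$ exceeds this bound, and put $\eta=\nu/K$.

Let $L$ be a large even integer and set
\[
\Delta=\frac1{2L+1},\qquad I_k=[(2k-1)\Delta,2k\Delta],\qquad H=\frac{\alpha K}{32\Delta}.
\]
We choose $a_k\in I_k$ in the order $k=L,\dots,1$. At stage $k$ the function $E_k$ is already defined. Divide $I_k$ into $K$ equal intervals, let $B_k$ be one over which the integral of $E_k$ is smallest, and let $a_k$ be its center. Let $\zeta_k$ be the piecewise linear function which equals $1$ on $B_k$ and $0$ outside the double interval $2B_k$. The intervals $2B_k$ are disjoint and lie in $[0,1]$. We define
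\[
g=g_0,\qquad\omega(u,a,\vp)=\sum_{k=1}^L\zeta_k(a)\,\chi(K^{k-1}u,K^{k-1}\vp).
\]

Statement (i) is clear, and (ii) follows from $E_0\le2+\sum X_k$ and Lemma \ref{blindlemma}, with $\delta=1$. For (iii), note that the proportion of $a\in2B_k$ for which $\omega(u,a,\vp_0-\lambda a)\ne0$ tends to $\nu/2$ as $\lambda\to\infty$, uniformly in $u$ and $\vp_0$. Also $\sum_k|2B_k|\le1/K$. The set is a finite union of rectangles by Lemma \ref{selector}(i).

We turn to (iv). For $i>k$ the point $a_i$ has distance at least $\Delta$ from $I_k$. Since $E_k\le2+\sum_{i>k}X_i$, Lemma \ref{blindlemma} gives
\[
\sum_{k=1}^L\int_{I_k}E_k\le2+\sum_i\int_{|a-a_i|\ge\Delta}X_i\le2+\frac{16}\Delta\le54L .
\]
So $\int_{I_k}E_k\le216$ for at least $L/4$ of the indices $k\le L/2$. For such $k$ we have $\int_{B_k}E_k\le216/K$. Hence there is a set $\Gamma_k\subset B_k$, of measure at least $\Delta/(2K)$, on which
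\begin{equation}\label{goodE}
E_k(a)\le C/\Delta .
\end{equation}
The union of these sets has measure at least $c/K$. By Lemma \ref{selector}(ii) it therefore suffices to prove
\begin{equation}\label{pointm}
m(a,s)\ge c\,\alpha s^{-\gamma}|G_s|\qquad\text{for }a\in\Gamma_k,\quad2^{-N}\le s\le1 .
\end{equation}

Fix such $a$ and $s$, and let
\[
V_\vp(\beta)=\int g_{k-1}(u,\beta+au)\,\chi(u,\vp+su)\,du .
\]
Then $\int V_\vp\,d\beta=P_s(\vp)$. As $k\le L/2$ and $L$ is large, $D_k\le7\Delta$. By Lemma \ref{blindlemma}(ii), $V_\vp$ is supported in $\{|\beta|\le8\Delta/K\}$.

Suppose that $\vp\in G_s$, so that $P_s(\vp)>\alpha$. Let $M_e$ be the supremum of $\chi(u,\vp+su)$ for $e/K\le u<(e+1)/K$. By the choice of $K$,
\[
\sum_eM_e\le KP_s(\vp)+K\alpha\le2KP_s(\vp).
\]
Since $V_\vp\le\sum_eM_e\,\pi_ag_{k,e}$, Minkowski's inequality and \eqref{goodE} give
\[
\|V_\vp\|_2^2\le4KP_s(\vp)^2E_k(a)\le CP_s(\vp)^2K/\Delta .
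\]
We apply Lemma \ref{pz} with $S=16\Delta/K$ and obtain
\begin{equation}\label{onenode}
|\{\beta:V_\vp(\beta)>Hs^{-\gamma}\}|\ge c\Delta/K,\qquad\vp\in G_s .
\end{equation}

Now use \eqref{nodes} with $k-1$ in place of $k$. Since $\zeta_k(a)=1$ and $K^{k-1}u_\be\in\Z$, a change of variable shows that
\[
W_s(a,\beta,\vp)=\sum_\be V_{\vp_\be}\big(K^{k-1}(\beta-\beta_\be)\big),
\]
where
\[
\vp_\be=K^{k-1}(\vp+su_\be),\qquad\beta_\be=-\sum_{i<k}e_iK^{-i}(a-a_i).
\]
For $i<k$ the numbers $a-a_i$ decrease with $i$ and are at least $\Delta$. If $\be$ and $\be'$ first differ at the place $i$, it follows that
\[
|\beta_\be-\beta_{\be'}|\ge(a-a_i)\Big(K^{-i}-\sum_{i<l<k}(K-1)K^{-l}\Big)\ge K^{1-k}\Delta .
\]
As $K>16$, the $K^{k-1}$ summands have disjoint supports in $\beta$. Each map $\vp\mapsto\vp_\be$ preserves Lebesgue measure on $\R/2\Z$. Hence, by \eqref{onenode}, the set in the definition of $m(a,s)$ has measure at least $c|G_s|\Delta/K$. This proves \eqref{pointm}.
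\end{proof}

\section{The main estimate}\label{main}

In this section we consider a hypersurface $x_n=h(x')$ in $\R^n$, $n\ge2$, and put $\gamma=n-1$. We assume that $h$ is smooth near a point $v^0\ne0$ of $\R^{n-1}$ and that $\partial_1^2h(v^0)>0$. Write
\[
\theta(v)=\partial_1h(v),\qquad\kappa(v)=\partial_1^2h(v).
\]
The map $v\mapsto(\theta(v),v_2,\dots,v_{n-1})$ is a diffeomorphism near $v^0$. Let $U$ be the inverse image of a small open box $\Theta\times U''$ about the image of $v^0$. We take it so small that the map is still a diffeomorphism near $\overline U$, and that $|v-v^0|\le|v^0|/10$ and $0<\kappa_0\le\kappa(v)\le\kappa_1$ on $U$. Then
\begin{equation}\label{slopes}
\int_U\phi(\theta(v))\,dv\approx\int_\Theta\phi(\theta)\,d\theta\qquad\text{for }\phi\ge0 .
\end{equation}
The constants $c,C$ may now depend on $n$, $h$ and $U$, but not on $N$. In this section $r$, $r_0$ and $R$ are powers of $2$, at least $1$.

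We embed the plane in $\R^n$ by $z=(u,b)\mapsto\tilde z=(u,0,\dots,0,b)$. For a function $F(z,\theta)$ of a point and a slope, let $\cA_rF$ be the density of the image of $F(z,\theta(v))\,dz\,dv$ under the map $(z,v)\mapsto\tilde z+r(v,h(v))$, $v\in U$. Explicitly,
\begin{equation}\label{Ar}
\cA_rF(x)=r^{-\gamma}\int F\big(u,\,x_n-rh(v),\,\theta(v)\big)\one_U(v)\,du,\qquad v=\frac{x'-ue_1}r .
\end{equation}
The operator $\cA_r$ is positive and commutes with translations in $z$. If $F$ vanishes for $|u|>1$, then
\begin{equation}\label{trivial}
\|\cA_rF\|_1\le C\|F\|_{L^1(\R^2\times\Theta)},\qquad\|\cA_rF\|_\infty\le2r^{-\gamma}\|F\|_\infty .
\end{equation}
A function $f(z)$ is regarded as a function of $(z,\theta)$ which does not depend on $\theta$.

\begin{theorem}\label{mainthm}
For all $A$ and $r_0$ there is a bounded probability density $f$, vanishing outside $Q_0=(-1,1)^2$, such that
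\[
\sum_{r\ge r_0}|\{\cA_rf>1\}|\ge A .
\]
\end{theorem}

We fix $N$ and let $\eta$ be as in Proposition \ref{model}. The first step is to transplant that proposition to a very small neighborhood of the origin. For an interval $I$ we denote by $3I$ its concentric triple.

\begin{lemma}\label{cluster}
Let $I$ be a closed interval with $3I\subset\overline\Theta$, and let $R$ and $\eps>0$ be given. For all sufficiently small $w>0$ there are a bounded function $g_w\ge0$ with $\int g_w=w$, and a compact set $Y_w\subset\R^2\times I$, such that
\begin{gather}
\iint_{Y_w}g_w(z)\,dz\,d\theta\le\eta|I|w,\label{cl1}\\
\big\|\cA_r[g_w\one_{\{\theta\notin3I\}}]\big\|_2^2\le\eps w\qquad\text{for }r<R,\label{cl2}\\
\sum_{r\ge R}\big|\{\cA_r[g_w\one_{Y_w}]>1\}\big|\ge cN\eta|I|w.\label{cl3}
\end{gather}
The support of $g_w$ and the projection of $Y_w$ to $\R^2$ lie in a disc about the origin whose radius is $O(w)$ as $w\to0$.
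\end{lemma}

\begin{proof}
Write $I=[a_0,a_0+\delta]$. Let $g$ and $\omega$ be given by Proposition \ref{model}, with a large $H$ to be chosen. Put
\[
\Lambda_0=R/\kappa_0,\qquad\varrho=2\delta(2\Lambda_0\kappa_1)^\gamma/H,\qquad\ell=w/\varrho,
\]
and let $\Lambda\in[\Lambda_0,2\Lambda_0]$, also to be chosen. With $S(u,b)=\ell(u,a_0u+\delta b)$ we define
\[
g_w(S(u,b))=\frac w{\ell^2\delta}\,g(u,b),\qquad
\omega_w(S(u,b),\theta)=\omega\Big(u,\frac{\theta-a_0}\delta,-\frac{\Lambda\theta}\ell\Big).
\]
Let $Y_w$ be the closure of the part of $S([0,1)^2)\times\R$ where $\omega_w\ne0$. The statement about supports is clear. For small $w$, \eqref{cl1} follows from Proposition \ref{model}(iii).

Fix $r$. In the $O$-terms below, the constants may depend on all parameters except $w$. We introduce coordinates $(y,\beta)$ by $x=(ry,\,rh(y)+\ell\delta\beta)$ and abbreviate
\[
a=\frac{\theta(y)-a_0}\delta,\qquad s=\frac{\Lambda\kappa(y)}r,\qquad\vp=-\frac{\Lambda\theta(y)}\ell,\qquad t_r=\frac\varrho{\delta r^\gamma}.
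\]
Then $dx=w\,t_r^{-1}dy\,d\beta$, and by the choice of $\varrho$,
\begin{equation}\label{match}
2\le t_rHs^{-\gamma}\le C\qquad\text{for }y\in U .
\end{equation}
In \eqref{Ar} replace $u$ by $\ell u$, so that $0\le u\le1$ and $v=y-\ell ue_1/r$. Taylor's formula gives
\begin{gather*}
\big(\ell u,\,x_n-rh(v)\big)=S\big(u,\,\beta+au+O(\ell)\big),\\
\frac{\theta(v)-a_0}\delta=a+O(\ell),\qquad-\frac{\Lambda\theta(v)}\ell=\vp+su+O(\ell).
\end{gather*}
The last relation is where the curvature distinguishes between the scales.

Since $g$ is Lipschitz in $b$, the function in \eqref{cl2} is at most $t_r\,\pi_ag(\beta)+O(\ell)$. It vanishes unless $\beta=O(1)$ and $y$ lies within $\ell$ of $\{v\in U:\theta(v)\notin3I\}$. With $T=|\Theta|/\delta$ we obtain from \eqref{slopes} and Proposition \ref{model}(ii) that
\[
\limsup_{w\to0}w^{-1}\big\|\cA_r[g_w\one_{\{\theta\notin3I\}}]\big\|_2^2\le Ct_r\delta(4T+16)\le C\varrho(4T+16).
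\]
We fix $H$ so large that the right hand side is less than $\eps$. Then \eqref{cl2} holds for small $w$.

Now let $U_I=\{y\in U:\theta(y)\in I\}$. If $y\in U_I$ and $w$ is small, then $v\in U$, and Proposition \ref{model}(i) shows that
\[
\cA_r[g_w\one_{Y_w}](x)\ge\cA_r[g_w\omega_w](x)=t_rW_s(a,\beta,\vp)+O(\ell).
\]
Here $W_s$ is continuous in all variables, has period $2$ in $\vp$, and vanishes for $|\beta|>1$. Let $\Psi(t)=\min((t-1)_+,1)$. This is a nondecreasing Lipschitz function with $\one_{[2,\infty)}\le\Psi\le\one_{(1,\infty)}$. Since $\theta(y)$ is one of a system of coordinates on $U$, the Riemann--Lebesgue lemma allows us to replace $\vp=-\Lambda\theta(y)/\ell$ by an average over a period in the limit $w\to0$. Thus
\begin{align*}
\liminf_{w\to0}w^{-1}\big|\{\cA_r[g_w\one_{Y_w}]>1\}\big|
&\ge\frac1{2t_r}\int_{U_I}\int_\R\int_{-1}^1\Psi\big(t_rW_s(a,\beta,\vp)\big)\,d\vp\,d\beta\,dy\\
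&\ge c\int_{U_I}m\big(a,\Lambda\kappa(y)/r\big)\,dy ,
\end{align*}
where we have used \eqref{match}.

The last integrand vanishes unless $R\le r\le2^{N+1}\Lambda_0\kappa_1$. For fixed $y$ the intervals $2^j[\Lambda_0\kappa(y),2\Lambda_0\kappa(y)]$, $j\in\Z$, tile $(0,\infty)$. Hence, by \eqref{slopes} and Proposition \ref{model}(iv),
\[
\int_{\Lambda_0}^{2\Lambda_0}\sum_{r\ge R}\int_{U_I}m\Big(a,\frac{\Lambda\kappa(y)}r\Big)dy\,\frac{d\Lambda}\Lambda
=\int_{U_I}\int m(a,s)\frac{ds}s\,dy\ge cN\eta\delta .
\]
We choose $\Lambda$ so that the sum over $r$ is at least its average. Then \eqref{cl3} holds for small $w$.
\end{proof}

By a \emph{configuration} we mean a pair $(f,Y)$, where $f$ is a bounded probability density vanishing outside $Q_0$ and $Y$ is a compact subset of $\R^2\times\overline\Theta$. We think of $Y$ as the set held in reserve, and we define
\[
\fm(f,Y)=\iint_Yf(z)\,dz\,d\theta,\qquad\Phi(f,Y)=\sum_{r\ge r_0}\big|\{\cA_r[f\one_Y]>1\}\big| .
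\]
By \eqref{trivial} only finitely many terms of the sum are nonzero.

\begin{proposition}\label{step}
There is a constant $c_1>0$, independent of $N$, for which the following holds. Let $(f,Y)$ be a configuration, $Q\subset Q_0$ an open square, and $I$ a closed interval with $3I\subset\overline\Theta$. Assume that $Y$ does not meet $Q\times3I$, and put $q=\int_Qf$. Then there is a configuration $(f',Y')$, with $f'=f$ outside $Q$ and $Y\subset Y'\subset Y\cup(Q\times I)$, such that
\begin{align}
\fm(f',Y')&\le\fm(f,Y)+2\eta q|I|,\label{st1}\\
\Phi(f',Y')&\ge\Phi(f,Y)+c_1N\eta q|I|.\label{st2}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $q>0$. Choose a compact set $Q'\subset Q$ with $q'=\int_{Q'}f\ge q/2$, and put $f_1=f\one_{Q'}$, $f_0=f-f_1$. Choose $R>r_0$ with $2R^{-\gamma}\|f\|_\infty\le1$. By \eqref{trivial}, only scales $r<R$ contribute to $\Phi(f,Y)$. Let $\eps_1>0$ be small, to be fixed at the end, and choose $t>0$ so that
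\[
\sum_{r_0\le r<R}\big|\{\cA_r[f\one_Y]>1+2t\}\big|\ge\Phi(f,Y)-\eps_1 .
\]
We apply Lemma \ref{cluster} with $\eps=\eps_1t^2/(20R)$ and $w=q'/M$, where $M$ is a large integer.

Let $z_1,\dots,z_M$ be independent random points, each with density $f_1/q'$. Define
\[
f'=f_0+\sum_{i=1}^Mg_w(\cdot-z_i),\qquad Y'=Y\cup\bigcup_{i=1}^M\big(Y_w+(z_i,0)\big).
\]
For large $M$ this is a configuration, $f'=f$ outside $Q$, and $Y'\subset Y\cup(Q\times I)$. The expectation $\bar f=\bbE f'=f_0+f_1*(g_w/w)$ tends to $f$ in $L^1$ as $M\to\infty$. Moreover $\|f_1*(g_w/w)\|_\infty\le\|f\|_\infty$.

\medskip
\noindent{\bf The old scales.}
Let $r<R$. The function $g_w(\cdot-z_i)$ is supported in $Q$, and $Y$ misses $Q\times3I$. So $\cA_r[g_w(\cdot-z_i)\one_Y]$ is dominated by a translate of the function in \eqref{cl2}. By independence,
\[
\bbE\,\big\|\cA_r[(f'-\bar f)\one_Y]\big\|_2^2\le M\eps w\le\eps .
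\]
Chebyshev's inequality shows that the sum $\sum_{r_0\le r<R}|\{\cA_r[f'\one_Y]>1\}|$ is at least
\[
\Phi(f,Y)-\eps_1-\sum_{r_0\le r<R}\Big(t^{-1}\big\|\cA_r[(f-\bar f)\one_Y]\big\|_1+t^{-2}\big\|\cA_r[(f'-\bar f)\one_Y]\big\|_2^2\Big).
\]
The $L^1$ terms tend to zero by \eqref{trivial}, and the sum of the $L^2$ terms has expectation at most $\eps_1/20$. Thus for large $M$ we have, with probability at least $9/10$,
\begin{equation}\label{old}
\sum_{r_0\le r<R}\big|\{\cA_r[f'\one_{Y'}]>1\}\big|\ge\Phi(f,Y)-3\eps_1 .
\end{equation}

\medskip
\noindent{\bf The new scales.}
For $r\ge R$ let $S_r=\{\cA_r[g_w\one_{Y_w}]>1\}$. Then $\cA_r[f'\one_{Y'}]>1$ on $\bigcup_i(S_r+\tilde z_i)$. For fixed $x$ the probability $P(x)$ that $x\in S_r+\tilde z_i$ satisfies
\[
P(x)\le\bbE\,\cA_r[g_w(\cdot-z_i)](x)=M^{-1}\cA_r[f_1*(g_w/w)](x)\le M^{-1},
\]
by \eqref{trivial} and the choice of $R$. Hence $x$ lies in the union with probability $1-(1-P(x))^M\ge MP(x)/2$. Since $\int P(x)\,dx=|S_r|$, the random variable
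\[
Z=\sum_{r\ge R}\Big|\bigcup_i(S_r+\tilde z_i)\Big|
\]
has expectation at least $Z_0/2$, where $Z_0=M\sum_{r\ge R}|S_r|$. As $Z\le Z_0$, we have $Z\ge Z_0/4$ with probability at least $1/3$. In that event, by \eqref{cl3},
\begin{equation}\label{new}
\sum_{r\ge R}\big|\{\cA_r[f'\one_{Y'}]>1\}\big|\ge\tfrac c8N\eta q|I| .
\end{equation}

\medskip
\noindent{\bf The mass in reserve.}
The random variable $\fm(f',Y)$ has expectation $\fm(\bar f,Y)$, which tends to $\fm(f,Y)$. Its variance is at most $M(w|\Theta|)^2$, which tends to zero. Next, let $\mathcal D$ be the disc of radius $O(w)$ in Lemma \ref{cluster}. By \eqref{cl1},
\[
\fm(f',Y')\le\fm(f',Y)+M\eta|I|w+|\Theta|\sum_{i=1}^M\int_{\mathcal D+z_i}\big(f'-g_w(\cdot-z_i)\big).
\]
Given $z_i$, the conditional expectation of the integrand is at most $2\|f\|_\infty$. The last sum therefore has expectation $O(Mw^2)=O(1/M)$. Since $Mw\le q$, we conclude that for large $M$ the inequality \eqref{st1} holds with probability at least $9/10$.

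Thus \eqref{st1}, \eqref{old} and \eqref{new} hold simultaneously with positive probability. Taking $3\eps_1=\frac c{16}N\eta q|I|$ we obtain \eqref{st2} with $c_1=c/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Start with $f=\frac14\one_{Q_0}$ and $Y=\emptyset$. By \eqref{st1} and \eqref{st2}, every configuration obtained by repeated use of Proposition \ref{step} satisfies
\begin{equation}\label{invariant}
\Phi(f,Y)\ge\tfrac12c_1N\,\fm(f,Y).
\end{equation}

Suppose that we have reached a configuration with $\fm(f,Y)\le|\Theta|/2$. Up to a null set, divide $Q_0\times\Theta$ into a grid of congruent boxes $Q\times3I$. Since $Y$ is compact, we can make the grid so fine that the boxes which miss $Y$ have total measure at least $|\Theta|/4$ with respect to $f\,dz\,d\theta$.

We apply Proposition \ref{step} to these boxes one after another. A step does not change the integral of the density over any square of the grid. It adds to $Y$ only a subset of $Q\times I$, which meets no other box. So the hypotheses remain valid for the boxes still to be treated. After all these steps $\Phi$ has increased by at least $c_1N\eta|\Theta|/12$, an amount which does not depend on the configuration.

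We repeat this procedure as long as $\fm\le|\Theta|/2$. If it never stops, then $\Phi$ tends to infinity. If it stops, then $\Phi\ge c_1N|\Theta|/4$ by \eqref{invariant}. Since $\cA_rf\ge\cA_r[f\one_Y]$ and $N$ is arbitrary, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{lower}, \ref{singular} and \ref{maximal}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $k=\dim\Sigma$. At some point of $\Sigma$ there is a tangent vector on which the second fundamental form is nonzero. After an orthogonal transformation we may therefore assume that $\Sigma$ contains a graph
\[
\{(v,h(v),h_*(v))\}\subset\R^k\times\R\times\R^{n-k-1}
\]
over a neighborhood of a point $v^0$ with $\partial_1^2h(v^0)>0$. Moving $v^0$ slightly, we may assume that $v^0\ne0$. We use \S\ref{main} for the graph of $h$ in $\R^{k+1}$, with $U$ so small that $h_*$ is Lipschitz on $U$.

Let $f$ be given by Theorem \ref{mainthm}, with large parameters $A'$ and $r_0$. Regard $f\,dz$ as a measure on $\R^{k+1}$, and let $F_0$ be its convolution with a nonnegative smooth approximate identity supported in a small ball. Then
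\[
B_r(x',x_{k+1}):=\int_UF_0\big(x'-rv,\,x_{k+1}-rh(v)\big)\,dv
\]
is the corresponding mollification of $\cA_rf$, and converges to it in $L^1$. We can thus choose $F_0$, supported in the ball of radius $2$ and with integral $1$, so that $\sum_{r\ge r_0}|\{B_r>1\}|\ge A'/2$.

If $k+1=n$ let $F=F_0$. Otherwise let $F=F_0\otimes\phi$, where $\phi\in C_c^\infty(\R^{n-k-1})$ is nonnegative and equals $1$ on the ball of radius $1+4\operatorname{Lip}(h_*)$. For given $(x',x_{k+1})$, any two points $v,v'$ which contribute to $B_r$ satisfy $r|v-v'|\le4$. Hence, if $B_r(x',x_{k+1})>1$, there is a unit ball of points $x_*\in\R^{n-k-1}$ for which
\[
\sigma_r*F(x',x_{k+1},x_*)\ge\int_UF\big((x',x_{k+1},x_*)-r(v,h(v),h_*(v))\big)\,dv=B_r(x',x_{k+1})>1 .
\]
On the support of $B_r$ we have $\big||x'|-r|v^0|\big|\le2+r|v^0|/10$. For large $r_0$ these supports are disjoint and lie in $\{|x'|\ge A\}$. The theorem follows by Fubini's theorem, on taking $A'$ large.
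\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
Suppose that the second fundamental form of $V$ is nonzero at a point $y_0$ with $\Omega(y_0)\ne0$. We may assume that $\Omega(y_0)=1$. Choose $\eps>0$ so that $\operatorname{Re}\Omega\ge1/2$ within distance $2\eps$ of $y_0$. The truncated cone
\[
\Sigma=\{ry:\ 1<r<2,\ y\in V,\ |y-y_0|<\eps\}
\]
is curved. Let $F$ be given by Theorem \ref{lower}, with $A$ large.

Let $|x|\ge A$ and $\sigma_{2^j}*F(x)>1$. Every $y\in V$ for which $x-ry\in\supp F$ for some $r>0$ is within $2C_\Sigma/A$ of $x/|x|$. One such $y$ is within $\eps$ of $y_0$, so for large $A$ all of them are within $2\eps$. As $F\ge0$, the first term in \eqref{Tdef} has real part at least $c\,\sigma_{2^j}*F(x)>c$.

For $|x|\ge A$ the second term equals $(\cK_0\one_{\{|\cdot|\ge1\}})*F(x)$, and this convolution has $L^q$ norm bounded independently of $A$. Hence $|\{|TF|>c/2\}|\ge A-C$, with $c$ and $C$ independent of $A$. Since $\|F\|_1\le C_\Sigma$, the operator is not of weak type $(1,1)$.
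\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
If $\Sigma$ is curved we apply Theorem \ref{lower}. Otherwise $\Sigma$ is an open subset of $W+b$, where $W$ is a linear subspace and $b\perp W$. If $b=0$ the operator is dominated by the Hardy--Littlewood maximal operator along $W$, and so is of weak type $(1,1)$.

Let $b\ne0$, and write $x=x_W+x_\perp$. Given $N$, let $\rho=2^N\sup_\Sigma|y|$. Let $F\ge0$ be a smooth function which equals $1$ on $\{|x_W|\le2\rho,\ |x_\perp|\le1\}$, with integral at most twice the measure of this set. For $j\le N$ we have $\sigma_{2^j}*F=\sigma(\Sigma)$ on $\{|x_W|\le\rho,\ |x_\perp-2^jb|\le1\}$. These sets have measure comparable to $\|F\|_1$, and those with $2^j|b|>2$ are disjoint. Now let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diverge}]
We use random translations as in Stein \cite{stein}. Let $m$ be a positive integer. Apply Theorem \ref{lower} with $A=2m4^mC_\Sigma$, and put $F_m=mF(2^l\cdot)$ with $l$ large. We obtain a set $E_m$ in the unit ball such that
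\[
|E_m|\ge4^m\|F_m\|_1,\qquad\sup_{j\ge m}\sigma_{2^{-j}}*F_m>m\quad\text{on }E_m .
\]
Take $\lceil m^{n+1}/|E_m|\rceil$ translates of $F_m$, by independent vectors uniformly distributed in the ball of radius $m+1$. Let $f$ be the sum of all these translates, for all $m$. Then $\|f\|_1\lesssim\sum m^{n+1}4^{-m}<\infty$. A point $x$ with $|x|\le m$ misses all the corresponding translates of $E_m$ with probability at most $e^{-cm}$. The first assertion follows from the Borel--Cantelli lemma and Fubini's theorem. For the second take $\Sigma=\{(y,|y|):1/2<|y|<1\}$.
\end{proof}

\section{The cone multiplier}\label{conesec}

\begin{proof}[Proof of Theorem \ref{cone}]
Let $\lambda=\frac{d-1}2$ and $P(u)=(1-u^2)_+^{d-1}$. The inverse Fourier transform on $\R^d$ of $(1-|\xi|^2)_+^\lambda$ is a nonzero multiple of $|y|^{1/2-d}J_{d-1/2}(|y|)$; see \cite[Ch.~IV]{swe}. By Poisson's integral for the Bessel function and a dilation,
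\[
\cF_d^{-1}[\rho_\lambda(\cdot,\tau)](y)=c_d|\tau|^d\int P(u)e^{-i\tau|y|u}\,du,\qquad c_d\ne0 .
\]
Let $|D|^d$ denote the operator on the line with multiplier $|\tau|^d$. For $F\in C_c^\infty(\R^{d+1})$, Fubini's theorem gives
\begin{align}
T_\lambda F(x,t)&=c_d\int_{\R^d}\int P(u)\,[|D_t|^dF](x-y,t-|y|u)\,du\,dy\notag\\
&=c_d\int_{\R^d}|y|^{-d}\big\langle|D|^dP,\ F(x-y,t-|y|\,\cdot\,)\big\rangle\,dy .\label{kernel}
\end{align}
The derivative $P^{(d-1)}$ has jumps at $\pm1$, so that as distributions
\begin{equation}\label{Pd}
P^{(d)}=2^{d-1}(d-1)!\,\big(\delta_{-1}+(-1)^d\delta_1\big)+Q\,\one_{[-1,1]}
\end{equation}
with a polynomial $Q$.

Suppose first that $d$ is even. Then $|D|^dP=\pm P^{(d)}$. By \eqref{kernel} and \eqref{Pd}, for $(x,t)\notin\supp F$,
\[
T_\lambda F(x,t)=c\int_{\R^d}\big[F(x-y,t-|y|)+F(x-y,t+|y|)\big]\frac{dy}{|y|^d}+\cK_0*F(x,t),
\]
where $c\ne0$ and $\cK_0(y,t)$ is a multiple of $|y|^{-d-1}Q(t/|y|)\one_{\{|t|\le|y|\}}$. In particular $|\cK_0(y,t)|\lesssim|(y,t)|^{-d-1}$, so that $\cK_0$ is square integrable outside the unit ball. This is the representation \eqref{Tdef} with $n=d+1$, with $\Omega$ a nonzero constant, and with
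\[
V=\{2^{-1/2}(y,\pm1):y\in S^{d-1}\}.
\]
The two components of $V$ are small spheres in $S^d$, whose second fundamental form vanishes nowhere. By Theorem \ref{singular}, $T_\lambda$ is not of weak type $(1,1)$.

Now suppose that $d$ is odd. Then $|D|^dP$ is, up to sign, the Hilbert transform of $P^{(d)}$. By \eqref{Pd} it is continuous away from $\pm1$, and near $u=1$ it equals $c(u-1)^{-1}+O(\log\frac1{|u-1|})$ with $c\ne0$. Apply $T_\lambda$ to a smooth approximate identity. By \eqref{kernel} the resulting functions converge pointwise on $\{x\ne0,\ |t|\ne|x|\}$ to
\[
\cK(x,t)=c_d|x|^{-d-1}(|D|^dP)(t/|x|).
\]
A weak type $(1,1)$ inequality would give $|\{|\cK|>1\}|<\infty$, by Fatou's lemma. But for suitable $c',C>0$ this set contains
\[
\{(x,t):\ |x|\ge C,\ 0<t-|x|<c'|x|^{-d}\},
\]
which has infinite measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{christ} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.

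\bibitem{crdf} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators, II}, Invent. Math. 93 (1988), 225--237.

\bibitem{cs} M. Christ and E. M. Stein, \emph{A remark on singular Calder\'on--Zygmund theory}, Proc. Amer. Math. Soc. 99 (1987), 71--75.

\bibitem{cordoba} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.

\bibitem{davies} R. O. Davies, \emph{On accessibility of plane sets and differentiation of functions of two real variables}, Proc. Cambridge Philos. Soc. 48 (1952), 215--232.

\bibitem{falconer} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. 53 (1986), 48--64.

\bibitem{feff} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem{gwz} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020), 551--581.

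\bibitem{hhy} Y. Heo, S. Hong and C. W. Yang, \emph{An endpoint estimate for the cone multiplier}, Proc. Amer. Math. Soc. 138 (2010), 1333--1347.

\bibitem{hns1} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. 206 (2011), 55--92.

\bibitem{hns2} Y. Heo, F. Nazarov and A. Seeger, \emph{On radial and conical Fourier multipliers}, J. Geom. Anal. 21 (2011), 96--117.

\bibitem{hong} S. Hong, \emph{Weak type estimates for cone multipliers on $H^p$ spaces, $p<1$}, Proc. Amer. Math. Soc. 128 (2000), 3529--3539.

\bibitem{keich} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. 31 (1999), 213--221.

\bibitem{sawyer} E. Sawyer, \emph{Families of plane curves having translates in a set of measure zero}, Mathematika 34 (1987), 69--76.

\bibitem{seeger} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996), 95--105.

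\bibitem{stw} A. Seeger, T. Tao and J. Wright, \emph{Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. 126 (2004), 607--647.

\bibitem{stein} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.

\bibitem{swa} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978), 1239--1295.

\bibitem{swe} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton Univ. Press, 1971.

\bibitem{wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{wolff} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
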